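\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\cH{\mathcal H}
\def\cF{\mathcal F}
\def\cN{\mathcal N}
\def\cE{\mathcal E}
\def\cR{\mathcal R}
\def\cB{\mathcal B}
\def\fQ{\mathfrak Q}
\def\Re{\operatorname{Re}}
\def\Ran{\operatorname{Ran}}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\epsilon}
\def\mr{m_{ren}}

\begin{document}

\title[Analyticity of the mass shell]{Analyticity of the mass shell in non-relativistic QED at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E(p)$ be the ground state energy at total momentum $p$ of a free electron, with or without spin, in non-relativistic QED with an ultraviolet cutoff and no infrared regularization. For every value of the fine structure constant $\alpha$ we prove that, outside countably many spheres, either $|\nabla E|$ equals the speed of light or $E$ is real analytic. For $|p|\le p_*<1$ and small $\alpha$ there are no exceptional spheres. In that range $E$ is jointly analytic in $(p,\alpha)$, and the renormalized mass converges at a linear rate as an infrared regularization is removed. Without spin, the same holds near $p=0$ for every $\alpha$, and the renormalized mass at $p=0$ is at most $1+C\alpha$. The proof uses a renormalization map on quadratic forms. Its small parameter comes from the differentiability of $E$ at a single point, so the coupling need not be small.
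\end{abstract}

\maketitle

\section{Introduction}

In this paper we study the regularity of the energy-momentum relation of a free electron in non-relativistic Quantum Electrodynamics (QED). Let $E(p,\sigma)$ be the bottom of the spectrum at total momentum $p$, where $\sigma\ge0$ measures an infrared regularization. The renormalized mass is
\begin{equation}
\mr(p,\sigma)=1/\partial_{|p|}^2E(p,\sigma).
\end{equation}
No gap separates $E(p,\sigma)$ from the continuum. For $\sigma=0$ the interaction has the same infrared scaling as the field energy, and in general there is no ground state in Fock space. Analytic perturbation theory therefore does not apply.

Building on \cite{BCFS}, Chen \cite{Ch} proved for spin $\frac12$, $|p|<\frac13$ and small $\alpha$ that $1<\mr<1+C\alpha$ uniformly in $\sigma$. He obtained the limit $\sigma\searrow0$ along subsequences. Fr\"ohlich and Pizzo \cite{FP} proved that $E(\cdot,0)$ is of class $C^2$ for small $p$ and $\alpha$; see \cite{KM} for the semi-relativistic model. To our knowledge, no higher derivative has been controlled. Analyticity is known at weak coupling for the Nelson model \cite{AH} and for a neutral atom \cite{FFS}. For the dipole approximation see \cite{IIMS}.

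Much less is known at arbitrary coupling. Hasler and Siebert \cite{HS1,HS2} constructed dressed ground states at $p=0$ and at almost all $|p|<1$, assuming an energy inequality when there is spin. Futakuchi \cite{Fu} recently proved lower bounds on the effective mass of the spinless model for all $\alpha$. He defines it by a $\limsup$, so as not to assume differentiability, and records that no general upper bound is known.

We go beyond these results in three respects.
\emph{(1)} For every $\alpha$, with or without spin, $E(\cdot,0)$ is real analytic wherever the electron is slower than light, apart from countably many values of $|p|$.
\emph{(2)} At weak coupling, $E$ is jointly analytic in $(p,\alpha)$ on any ball $|p|\le p_*<1$, uniformly in $\sigma$.
\emph{(3)} Without spin, the renormalized mass at $p=0$ exists and is finite for every $\alpha$.

We add soft photons shell by shell and dress each shell with a coherent transformation. This scheme is due to Pizzo \cite{Pi}, and goes back to Fr\"ohlich \cite{Fr}; for QED see \cite{CFP,FP}. Regularity of $E$ obtained from concavity was used in \cite{HS2} to bound the fluctuations of the velocity. Here we observe that differentiability at one point makes these fluctuations small at low energies, whatever the coupling. We then continue the dressed operators to complex parameters, and control them by form estimates that contract from scale to scale. Accidental degeneracies are handled by counterterms, which are shown to vanish.

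\subsubsection*{Notations}
The speed of light, $\hbar$ and the bare mass equal $1$. The dot product on $\C^3$ is bilinear. The norm of a triple of operators is the largest norm of a component. $X^\sharp$ stands for $X$ or $X^*$, and $\la X\ra_\psi=\la\psi,X\psi\ra$. Operator inequalities are meant in the sense of forms. The constant $C$ may change from line to line.

\section{Definition of the Model}

Let $s\in\{0,\frac12\}$ and $\cH=\C^{2s+1}\otimes\cF$, where $\cF$ is the bosonic Fock space over $L^2(\R^3\times\{+,-\})$, with vacuum $\Omega$. We suppress the polarization index: $\int dk$ includes the sum over it, and $\varepsilon(k)\in\R^3$ is the polarization vector. Let $H_f$, $P_f$, $N$ be the energy, momentum and number operators of the field. Let $\tau$ be the vector of Pauli matrices if $s=\frac12$, and $\tau=0$ if $s=0$.

Fix $\Lambda<\infty$ and a measurable $\kappa:[0,\infty)\to[0,1]$ that vanishes beyond $\Lambda$ and is not almost everywhere zero. Put $\kappa_0=\kappa$ and, as in \cite{Ch}, $\kappa_\sigma(t)=\min\{1,t/\sigma\}\kappa(t)$. Set
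\[
g(k)=\kappa_\sigma(|k|)|k|^{-1/2}\varepsilon(k),\qquad \varphi(f)=\int f(k)\,(a(k)+a^*(k))\,dk .
\]
Note that $\varphi$ is complex linear. With $A=\varphi(g)$, $B=\int ik\wedge g\,(a-a^*)\,dk$ and $e^2=\alpha$, the fiber Hamiltonian is
\begin{equation}\label{H}
H(p,\sigma)=\tfrac12\Pi^2+e\,\tau\cdot B+H_f,\qquad \Pi=p-P_f-eA .
\end{equation}
For all real $e$ it is bounded below and self-adjoint on the domain of $P_f^2+H_f$ \cite{Hi,HS1}. We write $E(p,\sigma)=\inf\operatorname{spec}H(p,\sigma)$. Conjugation with $(-1)^N$ shows that $E$ is even in $e$.

We use the following standard bound. If $|f|\le C|k|^{-1/2}$ and $f$ is supported in $|k|\le\rho$, then
\begin{equation}\label{field}
\|a^\sharp(f)\psi\|\le C\rho^{1/2}\|(H_f+\rho)^{1/2}\psi\| .
\end{equation}

\section{Main Theorem}

\begin{theorem}\label{main}
Let $s\in\{0,\frac12\}$.
\begin{itemize}
\item \underline{A.} For every $\alpha>0$ there is a countable set $Z\subset[0,\infty)$ with the following property. If $|p|\notin Z$, then $E(\cdot,0)$ is differentiable at $p$, and either $|\nabla E(p,0)|=1$ or $E(\cdot,0)$ is real analytic near $p$.

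\item \underline{B.} For every $p_*<1$ there are $\alpha_0,\sigma_0>0$ and a complex neighborhood $\mathcal U$ of $\{|p|\le p_*\}\times[0,\alpha_0]$ such that, for $0\le\sigma\le\sigma_0$, the function $(p,\alpha)\mapsto E(p,\sigma)$ extends holomorphically to $\mathcal U$, and
\[
\sup_{\mathcal U}|E(p,\sigma)-E(p,0)|\le C\sigma .
\]
For $|p|\le p_*$, $0\le\alpha\le\alpha_0$ and $0<\sigma\le\sigma_0$, $E(p,\sigma)$ is an eigenvalue of multiplicity $2s+1$.

\item \underline{C.} In this range, $\mr(p,\sigma)=1+\alpha m_1+\cdots$ is a convergent power series in $\alpha$. With $\theta$ the angle between $k$ and $p$,
\[
m_1=2\int\frac{\kappa_\sigma^2}{|k|}\,\frac{(|k|+k^2/2)^2\sin^2\theta+4s|k|^4\cos^2\theta}{(|k|-p\cdot k+k^2/2)^3}\,d^3k .
\]
Moreover $1+\alpha/C\le\mr(p,\sigma)\le1+C\alpha$, and
\begin{equation}\label{rate}
|\mr(p,\sigma)-\mr(p,0)|\le C\sigma .
\end{equation}

\item \underline{D.} Let $s=0$. For every $\alpha_0<\infty$ there are $p_*,\sigma_0>0$ for which the conclusions of B hold. In that range $\mr$ is finite, is analytic in $(p,\alpha)$, and satisfies \eqref{rate}. Furthermore,
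\begin{equation}\label{massbound}
1\le\mr(0,\sigma)\le1+4E(0,\sigma)+\tfrac{32\pi}3\alpha\Lambda\le1+\big(8\pi\Lambda^2+\tfrac{32\pi}3\Lambda\big)\alpha .
\end{equation}
\end{itemize}
\end{theorem}

\subsection{Remarks}
\emph{(1)} Parts B and C extend the main theorem of \cite{Ch} from $|p|<\frac13$ to any ball of radius less than $1$. They replace subsequences by a full limit with a rate, and two derivatives by analyticity. They also show that $E(p,0)$ and $\mr(p,0)$ are ordinary power series in $\alpha$, contrary to a remark in the introduction of \cite{Ch}.

\emph{(2)} The condition $p_*<1$ is optimal. At $\alpha=0$ the energy is $p^2/2$ for $|p|\le1$ and $|p|-\frac12$ for $|p|\ge1$, which is not $C^2$.

\emph{(3)} The analytic alternative in A occurs for every $\alpha$. Indeed, $E(p,0)\to\infty$ as $|p|\to\infty$, so $E(\cdot,0)$ has a minimum. Since $E-p^2/2$ is concave, $\nabla E$ is small near that minimum wherever it exists.

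\emph{(4)} By D, the mass studied in \cite{Fu} is a true second derivative and is finite for all $\alpha$. For $s=0$, $p=0$ and a sharp cutoff, $m_1$ is the coefficient of \cite{HiSp}, up to the normalization of $A$.

\emph{(5)} We do not prove that the exceptional set in A can be omitted. The proof shows that $E$ can fail to be analytic at a point of differentiability with $|\nabla E|<1$ only if the ground state is accidentally degenerate there, in the sense of Section~\ref{sec:mult}. We exclude kinks and such degeneracies only in the ranges of B and D. We say nothing about the structure of the set where $|\nabla E|=1$.

\subsection{Organization of the proof}
Sections~\ref{sec:apriori} and \ref{sec:shell} contain the basic estimates. Section~\ref{sec:mult} shows that at low scales a finite cluster of eigenvalues separates from the rest of the spectrum. The renormalization map is constructed in Section~\ref{sec:map} and iterated in Section~\ref{sec:flow}. Sections~\ref{sec:proof} and \ref{sec:mass} complete the proof.

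\section{A priori estimates and symmetries}\label{sec:apriori}

We take $\sigma=0$ unless stated otherwise, and write $z=(p,e)$. For $0\le\rho\le1$ let $\cH_\rho$ be the Hilbert space with photons $|k|\ge\rho$ only. Let $H_\rho(z)$ and $\Pi_\rho$ be given by \eqref{H} on $\cH_\rho$, and let $E_\rho(z)=\inf\operatorname{spec}H_\rho(z)$ for real $z$. Thus $E_0(z)=E(p,0)$. For $q\in\R^3$ put
\[
\cN_q=1+|q|+H_f+(P_f+q)^2,
\]
and let $\fQ_\rho$ be the form domain of $\cN_0$ in $\cH_\rho$. By \eqref{field}, for bounded real $z$ and uniformly in $q$ and $\rho$,
\begin{equation}\label{equiv}
\cN_q/C\le H_\rho(p-q,e)+|q|+C\le C\cN_q .
\end{equation}
For complex $z$ we regard $H_\rho(z)$ as a form on $\fQ_\rho$, polynomial in $z$.

\begin{lemma}\label{basic}
Let $z$ be real.
\begin{itemize}
\item[(i)] The spectrum of $H_\rho(z)$, with multiplicities, depends on $p$ only through $|p|$. The function $E_0$ is continuous in $z$, and is bounded below and $1$-Lipschitz in $p$. Also, $E_0-p^2/2$ is concave in $p$.
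\item[(ii)] $E_0-C\rho^2\le E_\rho\le E_0+C\sqrt\rho$, locally uniformly in $z$. The lower bound is uniform in $p$.
\item[(iii)] If $s=\frac12$, there is an antiunitary $\Theta$ with $\Theta^2=-1$ that commutes with $H_\rho(z)$ and $\Pi_\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
Rotation invariance is standard, and $E_0-p^2/2$ is an infimum of affine functions. Continuity and the lower bound follow from \eqref{field} and \eqref{equiv}.

Let $|k|\ge\rho$. Take trial states $a^*(f_n)\psi$, with $f_n$ normalized and their supports shrinking to $k$. They give $E_\rho(p,e)\le E_\rho(p-k,e)+|k|$. For $\rho=0$ this is the Lipschitz bound. For $\rho>0$, any shorter vector is a sum of two vectors of length $\rho$, so
\[
E_\rho(p,e)\le E_\rho(p-q,e)+|q|+2\rho\qquad(q\in\R^3).
\]
Setting $g=0$ on $|k|<\rho$ changes $H_0(z)$ by a form bounded by $C\sqrt\rho\,\cN_0$. The resulting operator is a direct integral of operators $H_\rho(p-q,e)+w$ with $w\ge|q|$. This proves the upper bound in (ii). Trial states $\psi\otimes\Omega$ give the lower bound.

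For (iii), which is Kramers degeneracy \cite{LMS}, let $\Theta$ be $i\tau_2$ times complex conjugation of the Fock space wave functions. It commutes with $H_f,P_f,A$ and anticommutes with $B$ and $\tau$.
\end{proof}

We call a real point $z_0=(p_0,e_0)$ \emph{subluminal} if $E_0(\cdot,e_0)$ is differentiable at $p_0$ and its gradient $v_0$ satisfies $|v_0|<1$. We fix such a point until the end of Section~\ref{sec:flow}, and constants may depend on it. There is $c\in(0,\frac18]$ with
\begin{equation}\label{sub}
E_0(p_0-q,e_0)+|q|-E_0(z_0)\ge8c|q|\qquad(q\in\R^3).
\end{equation}
Indeed, the left side is nondecreasing along rays. It is at least $\frac12(1-|v_0|)|q|$ for small $q$, and at least $|q|-C$ for all $q$.

\begin{definition}
A \emph{system} at scale $\rho>0$ is a tuple $S=(L,\Gamma,T,v,e)$. Here $L$ is a form on $\fQ_\rho$, $\Gamma$ is a triple of operators defined together with their adjoints on $\fQ_\rho$, $T$ is a triple of bounded operators, $v\in\C^3$ and $e\in\C$. We put
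\[
L(q)=L-q\cdot(\Gamma+v)+q^2/2,\qquad D(q)=\Re L(q)+|q| .
\]
\end{definition}

The basic example is
\begin{equation}\label{phys}
\big(H_\rho(z)-\cE,\ \Pi_\rho-v,\ e\tau,\ v,\ e\big),
\end{equation}
for which $L(q)=H_\rho(p-q,e)-\cE$. A system is \emph{physical at $z$} if it is unitarily equivalent to \eqref{phys} with $z,\cE,v$ real. The \emph{reference system} $S^r$ is \eqref{phys} with $z=z_0$, $\cE=E_0(z_0)$ and $v=v_0$. The distance $\eta$ of $S$ from $S^r$ is the largest of the numbers
\begin{gather*}
\sup_q\|\cN_q^{-1/2}(L(q)-L^r(q))\cN_q^{-1/2}\|,\qquad\|(\Gamma-\Gamma^r)^\sharp(H_f+1)^{-1/2}\|,\\
\|T-e_0\tau\|,\qquad|v-v_0|,\qquad|e-e_0| .
\end{gather*}
For \eqref{phys} we have $\eta\le C(|z-z_0|+|\cE-E_0(z_0)|+|v-v_0|)$ when $z$ is near $z_0$.

\begin{lemma}\label{stab}
If $\eta$ and $\rho$ are small and $\Re L\ge0$, then for all $q$
\[
D(q)\ge c|q|,\qquad\cN_q\le C(D(q)+1),\qquad\|(\Gamma-q)^\sharp\psi\|^2\le C\la D(q)+1\ra_\psi .
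\]
If $|q|\le c$, then also $D(q)\ge\frac12\Re L$.
\end{lemma}

\begin{proof}
By \eqref{sub} and Lemma~\ref{basic}(ii), $D^r(q)\ge8c|q|-C\rho^2$. By \eqref{equiv}, $\cN_q\le C(D^r(q)+1)$. Hence $D(q)\ge(1-C\eta)D^r(q)-C\eta$. This gives the second and third bounds, as well as $D(q)\ge4c|q|-2c^2$. The latter proves the first bound for $|q|\ge c$.

For $|q|\le c$ write $q=tq'$ with $|q'|=2c$ and $t\le\frac12$. Since $D(q)-q^2/2$ is affine along rays,
\[
D(q)\ge(1-t)\Re L+t\big(D(q')-2c^2\big)\ge\tfrac12\Re L+2c|q| .\qedhere
\]
\end{proof}

\section{Adding a shell of soft photons}\label{sec:shell}

For a form $L$ with $\Re L\ge0$ we use the norms
\[
\|\psi\|_{L,\rho}^2=\la\rho^{-1}\Re L+1\ra_\psi,\qquad[X]_{L,\rho}=\sup\frac{|\la\phi,X\psi\ra|}{\|\phi\|_{L,\rho}\|\psi\|_{L,\rho}} .
\]
Let $S$ be a system at scale $\rho$ with $\eta$ small, and let $0\le\rho'<\rho$. Then $\cH_{\rho'}=\cH_\rho\otimes\cF_s$, where $\cF_s$ is the Fock space of the shell $\rho'\le|k|<\rho$. Let $H_s,P_s,A_s,B_s$ be the field operators of the shell, and $Q_\Omega$ its vacuum projection. With all functions restricted to the shell, define
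\begin{gather*}
f=\frac{e\,v\cdot g}{|k|-v\cdot k},\qquad\cE_s=-\int(|k|-v\cdot k)f^2\,dk,\\
\Phi=\varphi(kf+eg)+\int(kf^2+2egf)\,dk,\qquad G=\Gamma-P_s,\\
L^0=L(P_s)+H_s,\qquad W=-\tfrac12(G\cdot\Phi+\Phi\cdot G)+\tfrac12\Phi^2+T\cdot B_s .
\end{gather*}
Here $L^0$ and $G$ are direct integrals over the joint spectrum of $(P_s,H_s)$, on which $|P_s|\le H_s$. They are defined on $\fQ_{\rho'}$. All these objects are holomorphic in $S$.

Suppose that $S$ is given by \eqref{phys} with real parameters, and that $f\in L^2$ (which is automatic if $\rho'>0$). With $Y=P_s+eA_s$,
\[
H_{\rho'}(z)-\cE=L-\Gamma\cdot Y+\tfrac12Y^2+T\cdot B_s+(H_s-v\cdot Y).
\]
The Weyl transformation $a\mapsto a+f$ sends $Y$ to $P_s+\Phi$, and $H_s-v\cdot Y$ to $H_s-v\cdot P_s+\cE_s$. It fixes $B_s$, because $f$ is real. Therefore it maps
\begin{equation}\label{weyl}
H_{\rho'}(z)-\cE\mapsto L^0+W+\cE_s,\qquad\Pi_{\rho'}-v\mapsto G-\Phi .
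\end{equation}
For complex parameters we work with the right sides of \eqref{weyl}, and no transformation is needed.

\begin{lemma}\label{shell}
Let $\eta,\rho$ be small and $\Re L\ge0$. Suppose that $[\Gamma]_{L,\rho}+\sqrt\rho\le x\le1$. Then $\Re L^0\ge cH_s$, and uniformly in $\rho'$,
\[
|\cE_s|\le C\rho,\qquad\|\Phi^\sharp\psi\|\le C\rho\|\psi\|_{L^0,\rho},\qquad[W]_{L^0,\rho}\le C\rho\sqrt x .
\]
\end{lemma}

\begin{proof}
We have $\Re L^0=D(P_s)+H_s-|P_s|\ge cH_s$ by Lemma~\ref{stab}. Since $|f|\le C|k|^{-3/2}$, the bounds on $\cE_s$ and $\Phi$ follow from \eqref{field}. The terms $\Phi^2$ and $T\cdot B_s$ contribute at most $C\rho^2$ to $[W]_{L^0,\rho}$.

It remains to bound $\la G^*\phi,\Phi\psi\ra$ for $\|\phi\|_{L^0,\rho}=\|\psi\|_{L^0,\rho}=1$; the term with the factors reversed is treated in the same way. Let
\[
\theta=\mathbf 1(H_s\le\rho/x),\qquad\theta_+=\mathbf 1(H_s\le\rho/x+\rho).
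\]
These projections commute with $G$ and $L^0$. We have $\|(1-\theta)\phi\|\le C\sqrt x$, so Lemma~\ref{stab} gives $\|G^*(1-\theta)\phi\|\le C(\sqrt\rho+\sqrt x)$. Thus $(1-\theta)\phi$ contributes at most $C\rho\sqrt x$.

For $\theta\phi$, note that $\theta\Phi=\theta\Phi\theta_+$ acts on $\cF_s$ only and has norm at most $C\rho/\sqrt x$. Since $\rho/x+\rho\le2\sqrt\rho\le c$, we have $\Re L\le2\Re L^0$ on $\Ran\theta_+$. Hence
\[
|\la\Gamma^*\theta\phi,\theta\Phi\psi\ra|\le Cx\cdot\rho/\sqrt x,\qquad|\la P_s\theta\phi,\Phi\psi\ra|\le C\rho^2/x\le C\rho\sqrt x .\qedhere
\]
\end{proof}

\section{The infrared multiplicity}\label{sec:mult}

For real $z$, let $0=\mu_1(z,\rho)\le\mu_2(z,\rho)\le\cdots$ be the min-max values of $(H_\rho(z)-E_\rho(z))/\rho$. The \emph{infrared multiplicity} is
\[
d(z)=\#\{j:\ \mu_j(z,\rho)\to0\text{ as }\rho\to0\}.
\]
By Lemma~\ref{basic}(iii), $d(z)\ge2s+1$. We speak of accidental degeneracy if the inequality is strict.

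\begin{proposition}\label{mult}
The number $d=d(z_0)$ is finite. As $(z,\rho)\to(z_0,0)$ with $z$ real:
\begin{itemize}
\item[(i)] $[\Pi_\rho-v_0]_{H_\rho-E_\rho,\rho}\to0$;
\item[(ii)] $\liminf\mu_{d+1}(z,\rho)\ge c$;
\item[(iii)] $\mu_d(z,\rho)\to0$, provided that $z$ is restricted to the set $\{d(z)=d\}$.
\end{itemize}
\end{proposition}

\begin{proof}
Use the system \eqref{phys} with $\cE=E_\rho(z)$ and $v=v_0$. It has $L\ge0$ and $\eta\to0$. From $H_\rho(p-q,e)\ge E_\rho(p-q,e)$ we get
\begin{equation}\label{conc}
q\cdot\Gamma\le L+q^2/2-\big(E_\rho(p-q,e)-E_\rho(p,e)+q\cdot v_0\big).
\end{equation}
For fixed $q$, the bracket converges to a limit which is $o(|q|)$ as $q\to0$. Take $q$ of length $\ell$ along the coordinate axes. Then $\pm\Gamma_j\le L/\ell+\omega(\ell)$ for $(z,\rho)$ close enough to $(z_0,0)$, where $\omega(\ell)\to0$ as $\ell\to0$. Since $\rho/\ell\to0$ for fixed $\ell$, this proves (i).

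Now let $\rho'=t\rho$ with $\frac14\le t\le\frac12$. The operator $L^0$ equals $L$ on $\Ran Q_\Omega$, and is at least $c\rho'$ on the complement. By (i) and Lemma~\ref{shell}, $\pm W\le o(1)(L^0+\rho)$. Fix $0<\xi<c/4$. Then \eqref{weyl} and the min-max principle give, for all $j$ and all $(z,\rho)$ near $(z_0,0)$,
\[
\mu_j(z,t\rho)\ge\min\{2\mu_j(z,\rho),c\}-\xi .
\]
Products of $n$ such factors $t$ fill the interval $[4^{-n},2^{-n}]$. Iteration therefore yields, for these $(z,\rho)$,
\begin{equation}\label{dich}
\mu_j(z,\rho)\ge2\xi\quad\Longrightarrow\quad\mu_j(z,\rho'')\ge c-\xi\ \text{ for all }\rho''\le\rho/C_\xi .
\end{equation}
This implies (iii) once $d<\infty$. It also implies (ii). Indeed, $\mu_{d+1}(z_0,\rho)$ does not tend to zero, so for small $\xi$ it exceeds $2\xi$ at arbitrarily small $\rho$. At such a fixed $\rho$, the same holds for nearby $z$ by continuity.

By \eqref{dich}, $d$ is finite if, for small fixed $\rho$, no $w<E_\rho+c\rho$ lies in the essential spectrum of $H_\rho(z_0)$. This is an HVZ-type statement, which we prove by a compactness argument in the spirit of \cite{GLL}. Suppose that $\psi_n$ is orthonormal and $\chi_n=(H_\rho-w)\psi_n\to0$. For $|k|\ge\rho$ let $R(k)=(H_\rho(p_0-k,e_0)+|k|-w)^{-1}$. By Lemma~\ref{stab} and $N\le H_f/\rho$, the operators $R(k)(N+1)^{1/2}$ are uniformly bounded. The pull-through formula reads
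\[
a(k)\psi_n=R(k)a(k)\chi_n+Y(k)\psi_n,\qquad Y(k)=e_0R(k)\big(g\cdot\Pi_\rho+i\tau\cdot(k\wedge g)\big).
\]
The first term tends to zero in $L^2(dk;\cH_\rho)$, since $\int\|(N+1)^{-1/2}a(k)\chi\|^2dk\le\|\chi\|^2$. The function $Y$ is a finite sum of norm-continuous operator functions multiplied by compactly supported scalar $L^2$ functions. It is thus a limit of simple functions in $L^2(dk;\cB(\cH_\rho))$.

Hence for each $\beta>0$ there is a finite-dimensional one-photon subspace such that, for large $n$, the expected number of photons of $\psi_n$ orthogonal to it is below $\beta$. Since $\la N\ra_{\psi_n}$ is bounded, the $\psi_n$ eventually lie within $2\sqrt\beta$ of a fixed finite-dimensional space. This contradicts orthonormality.
\end{proof}

\section{The renormalization map}\label{sec:map}

\begin{definition}
A \emph{reduced system} is a system together with an orthogonal projection $Q$ of rank $d$, with range in $\fQ_\rho$, such that:
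\begin{itemize}
\item $L$ is block diagonal with respect to $Q$;
\item the \emph{blocks} $M=QLQ$ and $V=Q\Gamma Q$ are traceless;
\item $L^\perp=L-M$ satisfies $\Re L^\perp\ge\frac12c\rho(1-Q)$.
\end{itemize}
Its \emph{size} is the largest of $\eta$ and
\[
\lambda=\|M\|/\rho,\qquad\nu=\|V\|,\qquad\eps=[\Gamma-V]_{L^\perp,\rho}+\sqrt\rho .
\]
\end{definition}

Consider a physical reduced system of small size. Then $Q$ is the spectral projection onto the lowest $d$ eigenvalues, $\cE$ is their mean, and $v$ is the normalized trace of $Q\Pi_\rho Q$. Thus $z$ and $\rho$ determine the system up to unitary equivalence, and they determine $\lambda,\nu,\eps$. We write $S(z,\rho)$ for \eqref{phys} with these choices of $Q,\cE,v$. Proposition~\ref{mult} shows that
\begin{equation}\label{entry}
S(z,\rho)\text{ is reduced, and its size tends to }0,\text{ as }(z,\rho)\to(z_0,0),\ d(z)=d .
\end{equation}

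\begin{theorem}\label{step}
There are constants $0<\gamma\le\frac14$, $\delta_*>0$ and $C$ with the following property. To each reduced system $S$ at scale $\rho$, of size at most $\delta_*$, one can assign a number $\Delta(S)$ and a reduced system $S'=\cR S$ at scale $\gamma\rho$, with projection $Q'=Q\otimes Q_\Omega$. With $x=\eps+\nu$, and $\Ran Q'$ identified with $\Ran Q$,
\begin{equation}\label{flow}
\begin{gathered}
\eps'\le\tfrac14\eps+2\nu,\qquad\|V'-V\|\le Cx^{3/2},\qquad\|M'-M\|\le C\rho\sqrt x,\\
\eta'\le\eta+C\sqrt x,\qquad|\Delta(S)|\le C\rho .
\end{gathered}
\end{equation}
For fixed $Q$, both $S'$ and $\Delta(S)$ are holomorphic in $S$. If $S$ is physical at $z$ with energy $\cE$, then $S'$ is physical at $z$ with energy $\cE+\Delta(S)$. All this remains true, with the same constants and the same reference system, if $\kappa$ is replaced by $\kappa_\sigma$.
\end{theorem}

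\begin{proof}
Let $\rho'=\gamma\rho$. We choose $\gamma$ in Step 3, and then take $\delta_*$ small. Constants other than $C_1$ may depend on $\gamma$. Of the form factor in the shell we use only that it lies between $0$ and $1$. Note that $\rho\le x^2$.

Lemmas~\ref{stab} and \ref{shell} apply with $L^\perp$ in place of $L$, and this replacement does not change $W$. Put
\[
D^0=\Re(L^0-M\otimes1),\qquad\|\psi\|_*^2=\la D^0/\rho'+1\ra_\psi .
\]
We give $\fQ=\fQ_{\rho'}$ this norm, so that the inclusions $\fQ\subset\cH_{\rho'}\subset\fQ^*$ are contractions. Let $[\,\cdot\,]_*$ be the corresponding norm of forms. We write $O_*(t)$ for a form with $[\,\cdot\,]_*\le Ct$. Then $W=O_*(\rho\sqrt x)$ and $\Phi=O_*(\rho)$. Moreover, $D^0Q'=0$ and $D^0\ge c\rho'(1-Q')$.

\emph{Step 1: the spectral projection.} The closed sectorial form $L^0$ commutes with $Q'$, and equals $M$ on $\Ran Q'$. We may assume $\|M\|\le c\rho'/8$. For $|\zeta|\le c\rho'/2$, on $\Ran(1-Q')$,
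\[
\Re(L^0-\zeta)\ge D^0-\tfrac58c\rho'\ge(D^0+\rho')/C .
\]
By the Lax--Milgram lemma, $R_0=(L^0-\zeta)^{-1}:\fQ^*\to\fQ$ has norm at most $C/\rho'$ on the circle $|\zeta|=c\rho'/2$. The Riesz projection of $L^0$ for this circle is $Q'$. By a Neumann series, the same bound holds for $R=(L^0+W-\zeta)^{-1}$. Let $\tilde Q$ be the Riesz projection of $L^0+W$. Then
\[
K:=\tilde Q-Q'=\frac1{2\pi i}\oint R_0WR\,d\zeta=\frac1{2\pi i}\oint RWR_0\,d\zeta .
\]
Since $L^0R_0=1+\zeta R_0$, and likewise for $R_0L^0$, we obtain
\begin{equation}\label{K}
\|K\|_{\fQ^*\to\fQ}\le C\sqrt x,\qquad\|L^0K\|_{\fQ^*\to\fQ^*}+\|KL^0\|_{\fQ\to\fQ}\le C\rho\sqrt x .
\end{equation}
Following Kato \cite[I.4.6]{Ka}, set
\begin{equation}\label{U}
U=(1-K^2)^{-1/2}\big(1+(2Q'-1)K\big).
\end{equation}
Then $U^{-1}=(1+K(2Q'-1))(1-K^2)^{-1/2}$ and $U\tilde QU^{-1}=Q'$. The operator $U$ is unitary if $\tilde Q$ is orthogonal. Each $u=U^{\pm1}-1$ is a convergent series of products of $Q'$ and $K$, with at least one factor $K$ in each term. By \eqref{K} and $\|L^0Q'\|\le\rho'$, we get $\|u\|_{\fQ^*\to\fQ}\le C\sqrt x$, and both $L^0u$ and $uL^0$ obey the bounds stated for $L^0K$ and $KL^0$. Therefore
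\[
U(L^0+W)U^{-1}=L^0+O_*(\rho\sqrt x).
\]

\emph{Step 2: the new system.} Let $b$ and $w$ be the normalized traces of the $Q'$-blocks of $U(L^0+W)U^{-1}$ and $U(G-\Phi)U^{-1}$. Define
\begin{gather*}
L'=U(L^0+W)U^{-1}-b,\qquad\Gamma'=U(G-\Phi)U^{-1}-w,\\
T'=UTU^{-1},\qquad v'=v+w,\qquad e'=e,\qquad\Delta(S)=\cE_s+b .
\end{gather*}
These are holomorphic in $S$. The claim about physical systems follows from \eqref{weyl}, since $U$ is then unitary. By Step 1, $|b|+\|M'-M\|\le C\rho\sqrt x$, and
\[
\Re L'^\perp=D^0+O_*\big(\rho(\lambda+\sqrt x)\big).
\]
For small $\delta_*$, this shows that $S'$ is reduced and that $[\,\cdot\,]_{L'^\perp,\rho'}\le\frac32[\,\cdot\,]_*$.

\emph{Step 3: contraction.} We claim that, with $C_1$ depending only on $c$,
\begin{equation}\label{contr}
[G-V\otimes1]_*\le C_1\sqrt\gamma\,\eps+C\rho .
\end{equation}
It suffices to check this on each fiber $P_s=q$, where the form is $\Gamma-V-q$.

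Let $|q|\le c$. Then $\Re L^\perp\le2D^0$. The gap condition gives
\[
\|(1-Q)\psi\|_{L^\perp,\rho}^2\le(1+2/c)\rho^{-1}\la\Re L^\perp\ra_\psi\le2(1+2/c)\gamma\|\psi\|_*^2 .
\]
Also $\|Q\psi\|_{L^\perp,\rho}\le\|\psi\|_*$ and $Q(\Gamma-V)Q=0$. So $\Gamma-V$ contributes at most $C_1\sqrt\gamma\,\eps$. The term $q$ contributes at most $C\rho$, because $c|q|\le D^0$.

Let $|q|>c$. Then $D^0\ge c^2$. By Lemma~\ref{stab}, both $\|\psi\|$ and $\|(\Gamma-V-q)\psi\|$ are at most $C\sqrt\rho\,\|\psi\|_*$. This proves \eqref{contr}.

In particular $G-\Phi=O_*(x)$, so $U(G-\Phi)U^{-1}=G-\Phi+O_*(x^{3/2})$. The $Q'$-block of $G-\Phi$ is $V$ plus a scalar of order $\rho$. Hence $|w|+\|V'-V\|\le Cx^{3/2}$, and
\[
\Gamma'-V'=(G-V\otimes1)+V\otimes(1-Q_\Omega)+O_*(x^{3/2}).
\]
Consequently
\[
\eps'\le\tfrac32\big(C_1\sqrt\gamma\,\eps+\nu+Cx^{3/2}\big)+\sqrt\gamma\,\eps .
\]
Choosing $(\frac32C_1+1)\sqrt\gamma\le\frac18$, and then $\delta_*$ small, we get $\eps'\le\frac14\eps+2\nu$.

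\emph{Step 4: the distance to the reference system.} From the definitions,
\[
U^{-1}(L'(q)+b)U=L(q+P_s)+H_s+(W+q\cdot\Phi).
\]
The last bracket is $W$ with $G-q$ in place of $G$. By \eqref{field}, its norm as a form relative to $\cN_q$ is at most $C\sqrt\rho$. In the same way, $L^r(q)$ at scale $\rho'$ equals $L^r(q+P_s)+H_s$ up to such an error. Since $\cN_{q+P_s}$, formed on $\cH_\rho$, is at most $\cN_q$ on $\cH_{\rho'}$, the difference $(L-L^r)(q+P_s)$ has norm at most $\eta$ relative to $\cN_q$. Likewise, $G-\Phi$ differs from the reference at scale $\rho'$ by $\Gamma-\Gamma^r$ and by terms of norm $C\sqrt\rho$ relative to $(H_f+1)^{1/2}$.

It remains to conjugate by $U$. Since $\la\cN_0\ra_\psi\le C\|\psi\|_*^2$, Step 1 gives $\|\cN_0^{1/2}u^\sharp\cN_0^{1/2}\|\le C\sqrt x$. Thus $H_f^{1/2}u^\sharp$ and the commutators of $u^\sharp$ with $P_f$ and $(G-\Phi)^\sharp$ have norms at most $C\sqrt x$. It follows that
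\[
\|\cN_q^{1/2}u^\sharp\psi\|\le C\sqrt x\,\|\cN_q^{1/2}\psi\|
\]
uniformly in $q$. So conjugation by $U$, and the subtraction of $b$ and $w$, add at most $C\sqrt x$ to each quantity in the definition of $\eta$.
\end{proof}

\section{The renormalization group flow}\label{sec:flow}

\subsection{Counterterms}
Let $\delta>0$ be small. By \eqref{entry}, there are $\rho_0>0$ and a complex ball $\cB$ centered at $z_0$ such that $S(z,\rho)$ is reduced and has size below $\delta/8$ whenever $z\in\cB$ is real, $d(z)=d$ and $\rho\le\rho_0$. By Proposition~\ref{mult} we may also assume that $L^\perp\ge\frac34c\rho_0(1-Q)$ for $S(z_0,\rho_0)$. Put $\rho_n=\gamma^n\rho_0$ and $\delta_n=2^{-n}\delta$.

Let $Q$ be the projection of $S(z_0,\rho_0)$. For complex $z$ near $z_0$, form the operator \eqref{U} from $Q$ and the corresponding Riesz projection of $H_{\rho_0}(z)$. Conjugate $H_{\rho_0}(z)$, $\Pi_{\rho_0}$ and $e\tau$ by it, and subtract the normalized traces $\cE_0(z)$ and $v(z)$ from the first two. After shrinking $\cB$, this gives a holomorphic family $S_0(z)$ of reduced systems with projection $Q$ and size below $\delta/8$. It is physical for real $z$.

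The blocks $M$ and $V$ are not contracted by $\cR$. We control them by the Lyapunov--Perron method.

\begin{proposition}\label{counter}
There are holomorphic functions $\cE$ and $\Xi$ on $\cB$, with $\Xi$ matrix-valued, such that for real $z\in\cB$:
\begin{itemize}
\item[(i)] if $\Xi(z)=0$, then $E_0(z)=\cE(z)$;
\item[(ii)] if $d(z)=d$, and $S(z,\rho_n)$ satisfies $\eps_n>8\nu_n$ for every $n\ge0$, then $\Xi(z)=0$.
\end{itemize}
\end{proposition}

\begin{proof}
Consider sequences $X=(M_n,V_n)_{n\ge0}$ of traceless blocks with
\[
\|X\|:=\sup_n\max\big\{\|M_n\|/(\rho_n\delta_n^{1/3}),\ 8\|V_n\|/\delta_n\big\}<1 .
\]
Let $\hat S_0$ be $S_0(z)$ with its blocks replaced by $X_0$. Given $\hat S_n$, let $X_n^+$ be the blocks of $\cR\hat S_n$, and let $\hat S_{n+1}$ be $\cR\hat S_n$ with these replaced by $X_{n+1}$. A replacement does not change $L^\perp$ or $\eps$. It changes $\eta$ by at most $C$ times the change of the blocks. By \eqref{flow} and induction,
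\[
\eps_n\le\delta_n,\qquad\eta_n\le C\sum_{m\le n}\delta_m^{1/2}.
\]
So all $\hat S_n$ are defined, and have size at most $\delta_*$ if $\delta$ is small. Put
\[
F(z,X)_n=-\sum_{m\ge n}(X_m^+-X_m).
\]
By \eqref{flow}, $F$ is holomorphic and $\|F\|\le C\delta^{1/6}\le\frac14$. By Cauchy's estimate, $F(z,\cdot)$ is a contraction on the ball of radius $\frac14$. It thus has a unique fixed point $X^*(z)$ in the unit ball, and $X^*$ is holomorphic in $z$. Since $X_n\to0$, a sequence is a fixed point exactly when $X_{n+1}=X_n^+$ for all $n$.

Let $\Xi(z)$ be $X_0^*(z)$ minus the blocks of $S_0(z)$. Along the flow with $X=X^*(z)$, set
\[
\cE_n(z)=\cE_0(z)+\sum_{m<n}\Delta(\hat S_m),\qquad\cE=\lim_n\cE_n .
\]
The limit is uniform, with $|\cE-\cE_n|\le C\rho_n$.

If $z$ is real and $\Xi(z)=0$, no block is ever changed. Then every $\hat S_n$ is physical, so $|\cE_n(z)-E_{\rho_n}(z)|\le\|M_n\|\to0$. Lemma~\ref{basic}(ii) gives (i).

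Under the hypothesis of (ii), apply \eqref{flow} to the systems $S(z,\rho_n)$. We get $\eps_{n+1}\le\frac12\eps_n$, so $\eps_n\le\delta_n/8$ and $\nu_n\le\delta_n/64$. Since $\|M_n\|\to0$, we also get
\[
\|M_n\|\le C\sum_{m\ge n}\rho_m\delta_m^{1/2}\le C\rho_n\delta_n^{1/2}.
\]
By induction, $\cR^nS_0(z)$ is defined and physical, has the same $\lambda,\nu,\eps$ as $S(z,\rho_n)$, and has $\eta\le C\sum_{m\le n}\delta_m^{1/2}$. Its blocks therefore form a fixed point in the unit ball. By uniqueness, $\Xi(z)=0$.
\end{proof}

\subsection{Vanishing of the counterterms}
If the velocity block $V$ dominates, it splits the lowest $d$ eigenvalues at all nearby values of $|p|$. This gives the following lemma.

\begin{lemma}\label{isol}
Let $\delta$ be small enough. Let $z=(p,e)\in\cB$ be real, with $p\ne0$ and $d(z)=d$. Suppose that there are radii $r\ne|p|$, arbitrarily close to $|p|$, with $d(rp/|p|,e)=d$. Then $\Xi(z)=0$.
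\end{lemma}

\begin{proof}
Otherwise, by Proposition~\ref{counter}, $\eps_n\le8\nu_n$ for some $n$. By \eqref{flow}, this implies $\eps_{n+1}\le4\nu_n$ and $|\nu_{n+1}-\nu_n|\le\frac14\nu_n$. Hence the inequality $\eps_n\le8\nu_n$ persists for all larger $n$. From then on $\nu_n/\rho_n$ is positive, and grows at each step by a factor between $3$ and $2/\gamma$.

Let $a>0$ be a small constant, chosen below independently of $\delta$. Take $r$ as in the hypothesis with $t=|r-|p||$ very small. There is such an $n$ with
\[
a\le t\nu_n/\rho_n\le2a/\gamma .
\]
We drop the index $n$. As $t\to0$, the set $\{h/t:\ |p+h|=r,\ |h|\le2t\}$ approaches a disc $\{y:\ y\cdot p=\pm|p|,\ |y|\le2\}$. This disc contains a basis of $\R^3$ with a bounded condition number. So there is $h$ with
\[
|p+h|=r,\qquad|h|\le2t,\qquad\|h\cdot V\|\ge t\nu/C .
\]
Up to an additive constant,
\[
H_\rho(p+h,e)=Y+L^\perp+h\cdot(\Gamma-V),\qquad Y=M+h\cdot V .
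\]
The matrix $Y$ is self-adjoint and traceless, with $(a/C-\delta)\rho\le\|Y\|\le(Ca+\delta)\rho$.

The last term has zero $Q$-block, and its norm $[\,\cdot\,]_{L^\perp,\rho}$ is at most $Ct\eps\le Ca\rho$. By the gap condition and the Schwarz inequality, it is bounded below by $-\frac12L^\perp-Ca^2\rho\,Q$ if $a$ is small. Thus the $d$-th min-max value is at least $\max\operatorname{spec}Y-Ca^2\rho$, while the lowest is at most $\min\operatorname{spec}Y$. Since $Y$ is traceless,
\[
\mu_d((p+h,e),\rho)\ge a/C-\delta-Ca^2 .
\]
On the other hand, $(p+h,e)\in\cB$ and $d(p+h,e)=d$ by rotation invariance. So the left side is at most twice the size of $S((p+h,e),\rho)$, hence at most $\delta$. This is a contradiction if $a$ is small and $\delta$ is small compared with $a$.
\end{proof}

\subsection{Ground states}

\begin{lemma}\label{ground}
Let $S_n$, $n\ge0$, be reduced systems at the scales $\rho_n$, of size at most $\delta_*$. Assume that they are physical at $z$ for the form factor $\kappa_\sigma$, and that $\sum_n\sqrt{\eps_n+\nu_n}<\infty$. Assume also that $\sigma>0$, or that the velocity $v$ of every $S_n$ vanishes. Then $E(p,\sigma)$ is an eigenvalue of $H(p,\sigma)$ of multiplicity $d$.
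\end{lemma}

\begin{proof}
Write $x_n=\eps_n+\nu_n$. Let $Q_n$ be the spectral projection of $H_{\rho_n}(z)$ onto its lowest $d$ eigenvalues, tensored with the vacuum projection of $|k|<\rho_n$. The dressing function $f$ of $S_n$, taken on $|k|<\rho_n$, is either zero or has norm at most $C\rho_n/\sigma$. By \eqref{weyl} and \eqref{K},
\[
\|Q_{n+1}-Q_n\|\le C\sqrt{x_n}+C\|f\| .
\]
So $Q_n$ converges in norm to a projection $Q_\infty$ of rank $d$. Unit vectors in $\Ran Q_n$ have energy at most $E_{\rho_n}+C\rho_n$, which tends to $E(p,\sigma)$. By lower semicontinuity of the form, $\Ran Q_\infty$ consists of ground states.

Conversely, let $\psi$ be a normalized ground state. Apply \eqref{weyl} and Lemma~\ref{shell} with $\rho=\rho_n$, $\rho'=0$ and $\cE=E_{\rho_n}(z)$. The Weyl transform $\psi_n$ of $\psi$ converges to $\psi$, because $\|f\|\to0$. It minimizes $L^0+W$, whose infimum is at most $C\rho_n\sqrt{x_n}$. Hence $\la L^0\ra_{\psi_n}\le C\rho_n\sqrt{x_n}$. The gap condition gives $\|(Q_\Omega-Q_n)\psi_n\|\to0$, where $Q_\Omega$ refers to $|k|<\rho_n$. Since $Q_\Omega\to1$ strongly, $Q_\infty\psi=\psi$.
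\end{proof}

\subsection{Minimal multiplicity}

\begin{theorem}\label{local}
Let $z_0$ be subluminal with $d(z_0)=2s+1$. Then for $0\le\sigma\le\rho_0$, the function $z\mapsto E(p,\sigma)$ extends holomorphically to $\cB$, and $|E(p,\sigma)-E(p,0)|\le C\sigma$ there. If $z\in\cB$ is real and $0<\sigma\le\rho_0$, then $E(p,\sigma)$ is an eigenvalue of multiplicity $2s+1$.
\end{theorem}

\begin{proof}
Every physical reduced system of small size now has $M=V=0$. For $d=1$ this is trivial. For $d=2$, the projection $Q$ commutes with $\Theta$, and a self-adjoint operator on $\C^2$ that commutes with an antiunitary of square $-1$ is a scalar.

Run the flow of Proposition~\ref{counter} with $X=0$ and form factor $\kappa_\sigma$. The initial system does not depend on $\sigma\le\rho_0$. For real $z$, induction shows that no block is changed and that all $\hat S_n$ are physical. Thus $\cE_n(z)$ is the ground state energy at scale $\rho_n$, and the holomorphic function $\lim\cE_n$ extends $E(p,\sigma)$. The flows for $\kappa_\sigma$ and $\kappa$ agree at all scales $\rho_n\ge\sigma$. Since $|\Delta(\hat S_n)|\le C\rho_n$, their limits differ by at most $C\sigma$. The last statement follows from Lemma~\ref{ground}.
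\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{Part A}
Fix $e$ and a unit vector $n$. For $d<\infty$ let $J_d=\{r>0:\ d(rn,e)=d\}$. For $J\subset\R$, let $J^\circ$ denote the set of non-isolated points of $J$. Then $J\setminus J^\circ$ is countable. Let $Z$ be the union of $\{0\}$, the sets $J_d\setminus(J_d^\circ)^\circ$, and the set of points at which $r\mapsto E_0(rn,e)$ is not differentiable. The last set is countable by concavity, so $Z$ is countable.

Let $r_0\notin Z$. Then $E_0(\cdot,e)$ is differentiable at $r_0n$, and its gradient has length at most $1$. Suppose that the length is less than $1$. Then $z_0=(r_0n,e)$ is subluminal, $d=d(z_0)$ is finite, and $r_0\in(J_d^\circ)^\circ$. So there are $r_i\in J_d^\circ$ with $r_i\to r_0$ and $r_i\ne r_0$. By Lemma~\ref{isol}, $\Xi(r_in,e)=0$ for large $i$. By the identity theorem, $\Xi(rn,e)=0$ for all $r$ near $r_0$. Proposition~\ref{counter}(i) now shows that $E_0(rn,e)=\cE(rn,e)$ is analytic near $r_0$. Since $r_0>0$ and $E_0$ is radial, this proves A.

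\subsection{Parts B and C}
For $|p_0|<1$ and $e_0=0$,
\[
H_\rho(z_0)-p_0^2/2\ge(1-|p_0|)H_f .
\]
Hence $E_0(p,0)=p^2/2$ near $p_0$, the point $z_0$ is subluminal, and $d(z_0)=2s+1$. Theorem~\ref{local} applies. The extension is even in $e$, and so is holomorphic in $\alpha$. Cover $\{|p|\le p_*\}\times\{0\}$ by finitely many of the resulting neighborhoods. The extensions agree on overlaps, since they agree at real points. This proves B.

The coefficient of $\alpha$ in $E(p,\sigma)$ is the limit of the corresponding coefficients of $\cE_n=E_{\rho_n}$. Second order perturbation theory gives it as
\[
\int\frac{\kappa_\sigma^2}{|k|}\Big(1-\frac{|p|^2\sin^2\theta+4s|k|^2}{|k|-p\cdot k+k^2/2}\Big)d^3k .
\]
Its second derivative in $|p|$ is $-m_1$. We have $1/C\le m_1\le C$, uniformly for $|p|\le p_*$ and small $\sigma$. After decreasing $\alpha_0$ and $\sigma_0$, part C follows from B and Cauchy's estimates.

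\subsection{Part D}
Let $s=0$. We use two results of Hiroshima \cite[Corollaries 3.6 and 3.8]{Hi}, valid for all real $e$ and all our form factors: $H(0,\sigma)$ has at most one ground state up to scalars, and $E(p,\sigma)\ge E(0,\sigma)$ for all $p$. Together with concavity and evenness in $p$, the second gives
\begin{equation}\label{dia}
E(0,\sigma)\le E(p,\sigma)\le E(0,\sigma)+p^2/2 .
\end{equation}
Thus every point $z_0=(0,e_0)$ is subluminal, with $v_0=0$. By rotation invariance, each $S(z_0,\rho_n)$ has $v=0$. By \eqref{dia} and Lemma~\ref{basic}(ii), $E_\rho(q,e_0)-E_\rho(0,e_0)\ge-C\sqrt\rho$. Taking $|q|=\rho^{1/4}$ in \eqref{conc} gives $\eps_n+\nu_n\le C\rho_n^{1/4}$. By Lemma~\ref{ground}, $H(0,0)$ has a ground state of multiplicity $d(z_0)$. Hence $d(z_0)=1$.

Theorem~\ref{local} therefore applies at $(0,e_0)$ for all $0\le e_0\le\sqrt{\alpha_0}$. A finite covering gives the conclusions of B. The lower bound in \eqref{massbound} follows from \eqref{dia}, and the upper bound is proved in the next section. By Cauchy's estimates, $\partial_{|p|}^2E$ then stays bounded away from zero once $p_*$ is decreased. The remaining claims follow.

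\section{Finiteness of the renormalized mass}\label{sec:mass}

Let $s=0$. We prove the upper bound in \eqref{massbound} by keeping the current term in the diamagnetic inequality. We use the Schr\"odinger representation that underlies the positivity results of \cite{Hi}.

Identify the one-photon space with the space of transverse vector fields, and write $\omega=|k|$. The components $g_j$ of $g$ become real and even vector fields. Consider the conjugation $(If)(k)=-\overline{f(-k)}$. It commutes with $\omega$, anticommutes with $k_j$, and fixes $ig_j$. Realize $\cF$ as the Gaussian $L^2$ space over the real subspace of $I$. Then $a(\cdot)\psi$ is the gradient $\nabla\psi$.

In this representation $e^{itP_{f,j}}$ is a rotation, and $e^{itA_j}$ is a translation times a positive density. By the Trotter formula, $Y_j=P_{f,j}+eA_j$ generates a positivity preserving unitary group. Therefore $|e^{itY_j}\psi|=e^{itY_j}|\psi|$. For real $y$ we get the pointwise bound
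\[
\big|(e^{itY_j}-1)|\psi|\big|\le\big|(e^{it(Y_j-y)}-1)\psi\big| ,
\]
and hence
\begin{equation}\label{kato}
\big\|Y_j|\psi|\big\|\le\|(Y_j-y)\psi\| .
\end{equation}

Let $\psi$ be a normalized polynomial in finitely many field variables with compactly supported test functions. Such polynomials span a form core. Put $R=|\psi|$. By the chain rule, $(\bar\psi/|\psi|)\nabla\psi=\nabla R+iJ$, where $\nabla R$ and $J$ take values in the real subspace. The symmetries of $\omega$, $k_1$ and $g_1$ under $I$ give
\begin{align*}
\la H_f\ra_\psi&=\la H_f\ra_R+\|\omega^{1/2}J\|^2,\\
|\la P_{f,1}\ra_\psi|&=2|\Re\la\nabla R,ik_1J\ra|\le2\la H_f\ra_\psi^{1/2}\|\omega^{1/2}J\|,\\
|\la A_1\ra_\psi|&=2|\Re\la Rg_1,iJ\ra|\le2\|\omega^{-1/2}g_1\|\,\|\omega^{1/2}J\| .
\end{align*}
Thus $y=\la Y_1\ra_\psi$ satisfies $|y|\le2b\|\omega^{1/2}J\|$, where
\[
b=\la H_f\ra_\psi^{1/2}+|e|\,\|\omega^{-1/2}g_1\| .
\]
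Let $p=(r,0,0)$. Then $\|(r-Y_1)\psi\|^2=\|(Y_1-y)\psi\|^2+(r-y)^2$. By \eqref{kato},
\[
\la H(p,\sigma)\ra_\psi\ge\la H(0,\sigma)\ra_R+\frac{(r-y)^2}2+\frac{y^2}{4b^2}\ge E(0,\sigma)+\frac{r^2}{2(1+2b^2)} .
\]
Along a minimizing sequence, $\limsup\la H_f\ra_\psi\le E(p,\sigma)$. We already know that $E$ is analytic near $p=0$. Letting $r\to0$, we conclude that $\partial_{|p|}^2E(0,\sigma)>0$ and
\[
\mr(0,\sigma)\le1+4E(0,\sigma)+4\alpha\|\omega^{-1/2}g_1\|^2 .
\]
Finally, $\|\omega^{-1/2}g_1\|^2\le\frac{8\pi}3\Lambda$, and the trial state $\Omega$ gives $E(0,\sigma)\le2\pi\alpha\Lambda^2$. This proves \eqref{massbound} and completes the proof of Theorem~\ref{main}.\qed

\end{document}
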